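\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\Delta}
\newcommand{\tp}{^{\mathsf T}}

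\title[Smooth limits of Picard number one]{Smooth limits of Fano and Calabi--Yau manifolds\\ of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension \(n\ge4\) we construct a smooth family of Fano manifolds of Picard number one over the punctured disc with a smooth non-K\"ahler limit. We do the same for simply connected Calabi--Yau manifolds and for canonically polarized manifolds. For every \(n\ge4\) we construct a smooth limit of Calabi--Yau manifolds with holonomy \(\mathrm{SU}(n)\) that is not bimeromorphic to any compact K\"ahler manifold with nef canonical bundle. For these holonomy groups, Yau's question on deformations of K\"ahler--Einstein manifolds therefore has a negative answer even up to bimeromorphic equivalence.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, \(\DD\) denotes a disc around the origin of \(\CC\). A
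\emph{smooth family} is a proper holomorphic submersion
\(\pi:\XX\to\DD\) with connected fibers \(X_t\), and we call \(X_0\) a
\emph{smooth limit} of the fibers with \(t\ne0\). A \emph{strict
Calabi--Yau manifold} is a simply connected projective manifold of
dimension \(n\ge3\) with trivial canonical bundle and \(h^{p,0}=0\) for
\(0<p<n\). Its Ricci-flat K\"ahler metrics have holonomy
\(\mathrm{SU}(n)\).

Hironaka \cite{Hironaka} found projective threefolds with a non-K\"ahler
smooth limit. Yau raised the possibility that a curvature condition
prevents this.

\begin{quest}\cite[Chapter~IX, Problem~55]{SY94}\label{quest:yau}
Must every deformation of a compact K\"ahler--Einstein manifold with
scalar curvature at most zero be K\"ahler?
\end{quest}

Li \cite{LiStable,LiII} proved that the answer is yes in dimension at
most three and gave counterexamples in all higher dimensions. These
counterexamples rest on one operation, used earlier by Oguiso and
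Schr\"oer \cite{OguisoSchroer}. A projective manifold contains several
disjoint projective spaces with homologous lines, and a Mukai flop is
applied to just one of them. The resulting manifolds have \(b_2\ge2\),
and each is bimeromorphic to a projective manifold with nef canonical
bundle. In the Ricci-flat case they are built from holomorphic
symplectic manifolds. Two problems remain.

The first is whether projectivity is closed under smooth limits when
\(b_2=1\). This is a classical issue for Fano manifolds. Siu \cite{Siu}
and Hwang \cite{Hwang} proved that projective spaces, and quadrics of
dimension at least three, are their own only smooth limits. Koll\'ar
\cite[\S5.3]{Kollar} and Nakamura \cite{Nakamura} obtained related
results for threefolds. Hwang and Mok \cite{HM98,HM05} proved rigidity
for rational homogeneous spaces of Picard number one, with one
exception found in \cite{PP}, under the assumption that the limit is
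K\"ahler. That assumption would be superfluous if smooth limits of Fano
manifolds of Picard number one were always projective. We show that
they are not, and that the same failure occurs for the other two signs
of the first Chern class.

\begin{theorem}[cf. Theorem~\ref{thm:even}]\label{thm:A}
Let \(n\ge4\) be even, and fix one of the following classes: Fano
manifolds, strict Calabi--Yau manifolds, canonically polarized
manifolds. There is a smooth family \(\pi:\XX\to\DD\) of
\(n\)-dimensional manifolds such that
\begin{enumerate}
\item for \(t\ne0\) the fiber \(X_t\) belongs to the chosen class, is
simply connected, and has \(\Pic(X_t)\simeq H^2(X_t,\ZZ)\simeq\ZZ\);
\item \(X_0\) is Moishezon, but it is neither K\"ahler nor an algebraic
variety;
\item no compact K\"ahler manifold is isomorphic to \(X_0\) in
codimension one.
\end{enumerate}
\end{theorem}

The second problem is whether Question~\ref{quest:yau} has a positive
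answer up to bimeromorphic equivalence. For irreducible holomorphic
symplectic manifolds it does. By Li \cite{LiI} and Liu--Shen
\cite[Theorem~1]{LiuShen}, a smooth limit of such manifolds is
bimeromorphic to one of them. For strict Calabi--Yau manifolds the known
conclusion is that the limit is Moishezon \cite[Theorem~1]{LiuShen}. We
show that this cannot be improved in the same way.

\begin{theorem}[cf. Theorem~\ref{thm:all}]\label{thm:B}
For every \(n\ge4\) there is a smooth limit of \(n\)-dimensional strict
Calabi--Yau manifolds that is not bimeromorphic to any compact K\"ahler
manifold with nef canonical bundle. For every \(n\ge4\) there is also a
smooth limit of \(n\)-dimensional canonically polarized manifolds with
\(b_2=1\) that has this property.
\end{theorem}

By \cite{LiStable,LiII} the bound \(n\ge4\) in Theorem~\ref{thm:B} is
optimal. Together with \cite{LiII} and Siu's theorem on K3 surfaces
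\cite{SiuK3}, it decides Question~\ref{quest:yau} for each irreducible
Ricci-flat holonomy group. The answer is positive exactly for
\(\mathrm{SU}(2)\) and \(\mathrm{SU}(3)\). For \(\mathrm{Sp}(k)\) with
\(k\ge2\) it is negative, but positive up to bimeromorphic equivalence.
For \(\mathrm{SU}(n)\) with \(n\ge4\) it is negative in both senses.
Moreover, our Calabi--Yau families are differentiably trivial, yet
their central fibers cannot be replaced by K\"ahler ones after any
finite base change (Corollary~\ref{cor:filling}). For projective
degenerations of holomorphic symplectic manifolds, finite monodromy
already suffices for such a replacement up to bimeromorphic
equivalence \cite{KLSV}.

The construction takes place in the double cover \(W\) of the variety of
quadrics of rank at most four, studied by Hosono--Takagi \cite{HT} and
Ottem--Rennemo \cite{OR}. Our punctured Fano fibers are the manifolds
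introduced in \cite{OR} for their torsion in \(H^3\). The variety \(W\)
is singular along the quadrics of rank at most two. At a quadric of rank
two its transverse singularity is the cone over \(\PP^a\times\PP^a\),
where \(n=2a\). We take complete intersections that just miss the
singular locus and move them until they meet it at one point. The total
space then has a single singular point, of this cone type, and we
replace that point by \(\PP^a\). The new family is smooth over the disc
(Proposition~\ref{prop:family}). Its second Betti number can be computed
on a punctured fiber, so the lines in \(\PP^a\) are rationally
null-homologous. Section~\ref{sec:models} uses this to exclude K\"ahler
models, and Section~\ref{sec:odd} treats odd dimensions.

The local model is the one in Huybrechts's deformation of an elementary
transformation \cite{Huybrechts}. Nonprojective small resolutions with
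torsion curves are also known for nodal threefolds of Artin--Mumford
type \cite{AM,KS}, but those curves persist under deformation. The new
point is that a homologically trivial exceptional locus can be made to
disappear in a smooth family.

We do not settle the first problem for Fano threefolds, or for Fano and
Calabi--Yau manifolds of odd dimension at least five. Our Fano manifolds
are not homogeneous, so the non-K\"ahler form of the Hwang--Mok theorem
remains open. We also do not know whether they are K\"ahler--Einstein.

\section{Preliminaries}\label{sec:prelim}

\subsection{Smooth families and Lefschetz theorems}\label{subsec:lef}
By Ehresmann's theorem a smooth family over a disc is differentiably
trivial. We identify the cohomology of its fibers in this way, and we
shrink the disc about zero without further comment.

We use the following Lefschetz theorem of Goresky and MacPherson
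\cite[Part~II, \S1.2]{GM}. Let \(V\) be a smooth connected
quasi-projective variety of dimension \(k+1\), with a quasi-finite
morphism to a projective space. Let \(D\subset V\) be the preimage of a
general hypersurface of a given degree. Then \(\pi_i(D)\to\pi_i(V)\) is
bijective for \(i<k\) and surjective for \(i=k\).

We also need a standard analogue for double covers. Let
\(\varpi:V'\to V\) be a double cover of a projective \(k\)-fold, branched
along a smooth ample divisor with complement \(j:U\hookrightarrow V\).
Then \(\varpi_*\QQ=\QQ\oplus j_!\mathbb L\) for a local system
\(\mathbb L\) on \(U\). Since \(U\) is smooth and affine,
\(H^i_c(U,\mathbb L)=0\) for \(i<k\). Hence
\begin{equation}\label{eq:cover}
 H^i(V,\QQ)\simeq H^i(V',\QQ)\qquad(i<k).
\end{equation}

\subsection{Divisors and small modifications}\label{subsec:div}
A Moishezon manifold has a smooth projective modification, and it is
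projective if it is K\"ahler. Its cohomology has a Hodge decomposition
\cite[Corollary~5.23]{DGMS}. If \(b_1=0\), it follows that
\(H^1(\OO)=0\), so line bundles are determined by their integral Chern
classes.

A big line bundle on a Moishezon manifold has positive degree on every
irreducible curve not contained in a certain proper analytic subset. To
see this, write a multiple of its pullback to a projective modification
as the sum of an ample and an effective divisor.

A bimeromorphic map of compact manifolds is an \emph{isomorphism in
codimension one} if neither it nor its inverse contracts a divisor. By
Hartogs's theorem, such a map identifies line bundles and their section
rings \(R(X,A)=\bigoplus_{k\ge0}H^0(X,A^k)\).

\subsection{Double covers of symmetric rank loci}\label{subsec:W}
Fix \(m\ge5\) and put
\[
 a=m-3,\qquad n=2a,\qquad c=2m-1 .
\]
Let \(P\) be the projective space of symmetric \(m\times m\) matrices,
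and let \(Z_r\subset P\) be the locus of rank at most \(r\). A quadratic
form of rank four on \(\CC^m\) has two families of maximal isotropic
subspaces, of dimension \(m-2\). Two such subspaces meeting in dimension
\(m-3\) lie in different families. The choice of a family defines an
unramified double cover of \(Z_4\setminus Z_3\), which extends to a
finite morphism
\[
 \sigma:W\longrightarrow Z_4
\]
from a normal projective variety. Put \(H=\sigma^*\OO(1)\),
\(\Sigma=\sigma^{-1}(Z_2)\) and \(W^\circ=W\setminus\Sigma\). We recall
the following facts from \cite[Sections~2 and~3.3]{OR}; see also
\cite[Section~2]{HT}.
\begin{enumerate}
\item[(W1)] \(W\) is irreducible of dimension \(4m-7=n+c\). Its singular
locus is \(\Sigma\), which has dimension \(2m-2=c-1\).
\item[(W2)] \(W\) is Gorenstein, with \(K_W=-2mH\).
\item[(W3)] Let \(G\) be the identity component of the group of
orthogonal similitudes of \(\CC^4\). It is an extension of \(\CC^*\) by
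\(\mathrm{SO}(4,\CC)\). The variety \(W^\circ\) is the base of a
principal \(G\)-bundle whose total space is the complement in
\(\Hom(\CC^m,\CC^4)\) of a closed subset of codimension \(m-2\).
\end{enumerate}

\section{The family and its small resolution}\label{sec:family}

We keep the notation of Section~\ref{subsec:W} and fix positive integers
\(d_1,\dots,d_c\). Let \(g_1,\dots,g_c\) be forms of these degrees on
\(P\). We call their common zero scheme on \(W\) a \emph{regular complete
intersection} if it misses \(\Sigma\) and is cut out transversally in
\(W^\circ\). It is then a projective manifold of dimension \(n\). By
(W1) and Bertini's theorem, general forms have this property. The next
lemma is essentially contained in \cite[Section~3]{OR}.

\begin{lemma}\label{lem:topology}
A regular complete intersection \(Y\) is connected and simply connected,
and \(H^2(Y,\ZZ)\simeq\ZZ\).
\end{lemma}

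\begin{proof}
Since \(m-2\ge3\), the total space in (W3) is \(4\)-connected. The
homotopy sequence gives \(\pi_1(W^\circ)\simeq\pi_0(G)=1\) and
\(\pi_2(W^\circ)\simeq\pi_1(G)\), which is a finitely generated abelian
group of rank one. Suppose first that the forms \(g_i\) are general. We
apply the Lefschetz theorem of Section~\ref{subsec:lef} to \(W^\circ\)
and its successive hypersurface sections. As \(n\ge4\), it shows that
\(Y\) is connected and that \(\pi_i(Y)\simeq\pi_i(W^\circ)\) for
\(i=1,2\). The Hurewicz theorem and universal coefficients give
\(H^2(Y,\ZZ)\simeq\ZZ\).

The tuples defining regular complete intersections form a Zariski open
subset of a vector space. This set is connected, so all regular complete
intersections of the given multidegree are diffeomorphic.
\end{proof}

Next we describe \(W\) near a quadric of rank two. The type of the
singularity is computed in \cite[Proposition~2.10]{OR}. We also need the
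local form of \(\sigma\).

Write a symmetric matrix in blocks of sizes \(2\) and \(a+1\):
\[
 q=\begin{pmatrix}A&B\\B\tp&D\end{pmatrix},\qquad
 q_0=\begin{pmatrix}A_0&0\\0&0\end{pmatrix},\qquad
 A_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
In the chart \(A_{12}=1\) of \(P\), and where \(A\) is invertible, we use
the coordinates
\[
 z=(A_{11},A_{22},B)\in\CC^{c-1},\qquad S=D-B\tp A^{-1}B .
\]
Both vanish at \(q_0\). Let
\[
 C=\{M\in\mathrm{Mat}_{a+1}(\CC):\rank M\le1\},\qquad s(M)=M+M\tp .
\]
Thus \(C\) is the affine cone over the Segre embedding of
\(\PP^a\times\PP^a\). It is normal of dimension \(n+1\), and it is smooth
away from its vertex.

\begin{lemma}\label{lem:local}
For a small ball \(U\) about \(z=0\), the part of \(W\) over
\(\{z\in U\}\) is isomorphic to \(U\times C\), with
\(\sigma(z,M)=(z,s(M))\). In particular \(\sigma^{-1}(q_0)\) is a single
point \(p=(0,0)\).
\end{lemma}

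\begin{proof}
A unipotent change of basis, holomorphic in \(z\), transforms \(q\) into
\(A\oplus S\). Hence the part of \(Z_4\) under consideration is
\(U\times T\), where \(T\) is the variety of symmetric matrices of rank at
most two.

The linear map \(s\) sends \(C\) onto \(T\). It is finite on \(C\), because
a skew-symmetric matrix of rank at most one is zero. For \(M=xy\tp\), the
quadratic form of \(s(M)\) is \(v\mapsto2(x\tp v)(y\tp v)\). So over the
matrices of rank two, \(s\) is the unramified double cover that orders
the two linear factors.

For small \(U\), choose an isotropic line \(e(z)\) of \(A\) depending
holomorphically on \(z\). When \(x\) and \(y\) are independent, assign to
\((z,xy\tp)\) the subspace \(e(z)\oplus\ker x\tp\). It is isotropic for
\(A\oplus S\) and has dimension \(m-2\). Exchanging \(x\) and \(y\) gives a
second such subspace, which meets the first in dimension \(m-3\) and so
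lies in the other family. This identifies \(U\times C\) with \(W\) over the
locus of rank four. Both spaces are normal and finite over \(U\times T\),
and in both the preimage of that locus is dense. The identification
therefore extends over \(U\times T\).
\end{proof}

\begin{proposition}\label{prop:family}
Put \(\kappa=d_1+\dots+d_c-2m\). There are a smooth family
\(\pi:\XX\to\DD\) of \(n\)-dimensional manifolds and a morphism
\(h:\XX\to P\) with the following properties. We write \(H\) also for
\(h^*\OO(1)\).
\begin{enumerate}
\item For \(t\ne0\), the fiber \(X_t\) is a regular complete intersection
of multidegree \((d_1,\dots,d_c)\), and \(h_t\) is the restriction of
\(\sigma\).
\item The fiber \(F=h_0^{-1}(q_0)\) is isomorphic to \(\PP^a\). All other
fibers of \(h_0\) are finite.
\item \(K_{X_t}\simeq H^{\kappa}|_{X_t}\) for all \(t\).
\item All fibers are simply connected, with \(H^2(X_t,\ZZ)\simeq\ZZ\).
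\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. Choice of the equations.}
Choose \(g_i\) general among the forms of degree \(d_i\) that vanish at
\(q_0\), and regard these forms as functions in the chart \(A_{12}=1\).
Their differentials at \(q_0\) can be prescribed arbitrarily. We may
therefore assume the following two open conditions.
\begin{enumerate}
\item[(a)] The matrix \((\partial g_i/\partial z_j)_{1\le i,j\le c-1}\) is
invertible at \(q_0\). Thus near \(q_0\) the equations
\(g_1=\dots=g_{c-1}=0\) are equivalent to \(z=\varphi(S)\), with
\(\varphi\) holomorphic and \(\varphi(0)=0\).
\item[(b)] There is an invertible symmetric matrix \(\beta\) such that
\[
 g_c(\varphi(S),S)=\tr(\beta S)+O(|S|^2).
\]
\end{enumerate}
Let \(Y_0\subset W\) be the common zero scheme of \(g_1,\dots,g_c\). By
Lemma~\ref{lem:local}, the linear systems from which we have chosen have
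no base points on \(W\setminus\{p\}\). Bertini's theorem shows that
\(Y_0\cap W^\circ\) is cut out transversally. Since \(\dim\Sigma=c-1\), we
also have \(Y_0\cap\Sigma=\{p\}\).

\smallskip\noindent\emph{Step 2. The singular total space.}
Define
\[
 \YY=\{(w,t)\in W\times\DD:\
 g_1=\dots=g_{c-1}=0,\ \ g_c=t\,A_{12}^{\,d_c}\}.
\]
It is proper over \(\DD\), with central fiber \(Y_0\). By Step~1, at every
point of \(Y_0\setminus\{p\}\) the space \(\YY\) is a manifold and \(t\) is a
submersion.

Near \((p,0)\) we use Lemma~\ref{lem:local}. By (a), the first \(c-1\)
equations say that \(z=\varphi(s(M))\). The last equation determines
\(t\). Hence the projection to \(M\) identifies a neighborhood of
\((p,0)\) in \(\YY\) with a neighborhood of the vertex in \(C\). By (b), in
these coordinates
\begin{equation}\label{eq:t}
 t=\tr\bigl(\beta(M+M\tp)\bigr)+O(|M|^2).
\end{equation}
This neighborhood meets \(\Sigma\times\DD\) only at the vertex. By
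compactness of \(Y_0\), after shrinking the disc \((p,0)\) is the only
point of \(\YY\) over \(\Sigma\).

\smallskip\noindent\emph{Step 3. The small resolution.}
Let
\[
 \widetilde C=\{([x],M)\in\PP^a\times C:\ \text{every column of }M
 \text{ lies in }\CC x\}.
\]
This is the total space of \(\OO_{\PP^a}(-1)^{\oplus(a+1)}\). The
projection \(\widetilde C\to C\) is proper. It is an isomorphism away from
the vertex, and its fiber over the vertex is the zero section
\(F\simeq\PP^a\). Replace the neighborhood of \((p,0)\) found in Step~2 by
its preimage in \(\widetilde C\). This gives a proper modification
\(\XX\to\YY\), and we let \(\pi\) and \(h\) be the induced maps to \(\DD\)
and \(P\).

We check that \(\pi\) is a submersion along \(F\). On the chart \(x_j=1\) of
\(\widetilde C\), write \(M=xy\tp\). The remaining entries of \(x\) and the
entries of \(y\) are coordinates, and \(F=\{y=0\}\). Formula \eqref{eq:t}
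becomes
\[
 t=2\,y\tp\beta x+O(|y|^2).
\]
The derivative with respect to \(y\) along \(F\) is \(2\beta x\). It is
nonzero because \(\beta\) is invertible and \(x\ne0\).

Thus \(\XX\) is a manifold and \(\pi\) is a submersion along the whole
central fiber. By properness this holds everywhere after shrinking the
disc. Assertions (1) and (2) follow from the construction and the
finiteness of \(\sigma\).

\smallskip\noindent\emph{Step 4. Topology and the canonical bundle.}
Lemma~\ref{lem:topology} and Ehresmann's theorem show that all fibers
are connected and satisfy (4). Adjunction in \(W^\circ\), together with
(W2), gives (3) for \(t\ne0\) and on \(X_0\setminus F\). The codimension of
\(F\) in \(X_0\) is \(a\ge2\), so the isomorphism extends across \(F\).
\end{proof}

\section{K\"ahler models of the central fiber}\label{sec:models}

The following criterion covers all our examples.

\begin{proposition}\label{prop:models}
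Let \(X\) be a compact connected complex manifold with \(b_1(X)=0\), and
let \(h:X\to Q\) be a morphism to a projective variety. Assume the
following.
\begin{enumerate}
\item[(i)] The union \(E\) of the positive-dimensional components of the
fibers of \(h\) is nonempty and has codimension at least two in \(X\).
\item[(ii)] \(H^2(X,\QQ)\) is spanned by pullbacks of Chern classes of line
bundles on \(Q\).
\item[(iii)] The rational Chern class of every big line bundle on \(X\) is
the pullback of an ample rational class on \(Q\).
\end{enumerate}
Then \(X\) is Moishezon, and the following hold.
\begin{enumerate}
\item \(X\) is neither K\"ahler nor an algebraic variety.
\item No compact K\"ahler manifold is isomorphic to \(X\) in codimension
one.
\item Suppose that \(c_1(K_X)\) is the pullback of a nef rational class on
\(Q\). Then no compact K\"ahler manifold with nef canonical bundle is
bimeromorphic to \(X\).
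\end{enumerate}
\end{proposition}

\begin{proof}
Let \(f:X\to Y\) be the Stein factorization of \(h\). The normal space \(Y\)
is finite over \(Q\), hence projective. The map \(f\) is bimeromorphic and
is an isomorphism outside \(E\), so \(X\) is Moishezon. Note that \(Y\) is
singular. Otherwise the Jacobian determinant of \(f\) would vanish only
in codimension at least two, hence nowhere, and \(E\) would be empty.

(1) A positive-dimensional fiber of \(h\) is Moishezon and so contains a
curve \(\ell\). By (ii), every class in \(H^2(X,\QQ)\) has degree zero on
\(\ell\). This excludes a K\"ahler form. If \(X\) were an algebraic
variety, we could choose an affine open set meeting \(\ell\), and a
regular function on it that vanishes at a point of \(\ell\) but not along
\(\ell\). The closure of its zero divisor would have positive degree on
\(\ell\).

(2) Suppose that a compact K\"ahler manifold \(X'\) is isomorphic to \(X\)
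in codimension one. It is Moishezon, hence projective. Let \(A'\) be an
ample line bundle on \(X'\), and let \(A\) be the corresponding line bundle
on \(X\). Their section rings agree, so \(A\) is big. By (iii) and
Section~\ref{subsec:div}, a positive power of \(A\) is isomorphic to
\(f^*A_Y\) for an ample line bundle \(A_Y\) on \(Y\). Consequently
\[
 X'\simeq\Proj R(X',A')\simeq\Proj R(X,A)\simeq\Proj R(Y,A_Y)\simeq Y .
\]
This is impossible, since \(Y\) is singular.

(3) Let \(X'\) be a compact K\"ahler manifold bimeromorphic to \(X\), with
\(K_{X'}\) nef. Again \(X'\) is projective. Choose a projective manifold
\(\widehat X\) with modifications \(u:\widehat X\to X\) and
\(v:\widehat X\to X'\), and write
\[
 K_{\widehat X}=u^*K_X+E_u=v^*K_{X'}+E_v .
\]
Since \(X\) and \(X'\) are smooth, \(E_u\) and \(E_v\) are effective. Their
supports are the unions of all \(u\)-exceptional and all
\(v\)-exceptional prime divisors, respectively.

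The class \(u^*K_X\) is nef, and it has degree zero on the curves
contracted by \(f\circ u\). Therefore \(E_u-E_v\) is
\((f\circ u)\)-nef and \(E_v-E_u\) is \(v\)-nef. We also have
\[
 (f\circ u)_*(E_v-E_u)\ge0,\qquad v_*(E_u-E_v)\ge0 .
\]
The negativity lemma \cite[Lemma~3.39]{KM}, applied to the projective
birational morphisms \(f\circ u\) and \(v\), gives \(E_u=E_v\). Thus \(u\)
and \(v\) contract the same divisors. Then \(X\) and \(X'\) are isomorphic
in codimension one, contrary to (2).
\end{proof}

When \(b_2(X)=1\), conditions (ii) and (iii) follow from (i). Indeed, the
pullback of an ample class on \(Q\) has positive degree on a curve through
a general point of \(X\), so it spans \(H^2(X,\QQ)\). A big class also has
positive degree on such a curve, so it is a positive multiple of this
pullback.

\begin{theorem}\label{thm:even}
Let \(n\ge4\) be even and let \(\kappa\ge-1\) be an integer. There is a
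smooth family \(\pi:\XX\to\DD\) of simply connected \(n\)-dimensional
manifolds with the following properties.
\begin{enumerate}
\item For \(t\ne0\) the fiber \(X_t\) is projective, with
\(\Pic(X_t)\simeq H^2(X_t,\ZZ)\simeq\ZZ\). It is Fano if \(\kappa=-1\),
strict Calabi--Yau if \(\kappa=0\), and canonically polarized if
\(\kappa>0\).
\item The fiber \(X_0\) is Moishezon and is neither K\"ahler nor an
algebraic variety. It is not isomorphic in codimension one to a compact
K\"ahler manifold.
\item If \(\kappa\ge0\), then \(X_0\) is not bimeromorphic to a compact
K\"ahler manifold with nef canonical bundle.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:family} with \(m=n/2+3\),
\(d_1=\dots=d_{c-1}=1\) and \(d_c=\kappa+2\). For \(t\ne0\) the bundle \(H\)
is ample on \(X_t\), and \(K_{X_t}\simeq H^\kappa\). Since \(b_1=0\) and
\(b_2=1\), Hodge theory gives \(H^1(X_t,\OO)=H^2(X_t,\OO)=0\). Hence
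\(\Pic(X_t)\simeq H^2(X_t,\ZZ)\).

If \(\kappa=0\), the Beauville--Bogomolov theorem \cite{Beauville} writes
the simply connected manifold \(X_t\) as a product of strict Calabi--Yau
and irreducible holomorphic symplectic manifolds. The equality \(b_2=1\)
allows only one factor, and \(h^{2,0}=0\) excludes a symplectic one. This
proves (1).

The morphism \(h_0:X_0\to P\) satisfies condition (i) of
Proposition~\ref{prop:models}, with \(E=F\) of codimension \(n/2\ge2\).
Conditions (ii) and (iii) hold because \(b_2(X_0)=1\). Finally,
\(K_{X_0}\simeq h_0^*\OO(\kappa)\). Assertions (2) and (3) follow.
\end{proof}

\begin{remark}
For \(n=4\) the variety \(Z_4\) is the discriminant quintic in the space
\(\PP^{14}\) of quadrics in \(\PP^4\). The Fano fibers are double covers of
its sections by linear subspaces \(\PP^5\), and they have
\((-K)^4=10\). The limit is reached when the \(\PP^5\) acquires one quadric
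of rank two. Its anticanonical bundle is big and globally generated. The
Calabi--Yau fibers are double covers of sections of \(Z_4\) by a \(\PP^6\)
and a quadric. In both cases \(F\) is a plane, and by Step~3 its normal
bundle in \(X_0\) is
\(\ker(\OO(-1)^{\oplus3}\to\OO)\simeq\Omega^1_{\PP^2}\).
\end{remark}

\section{Non-K\"ahler limits in odd dimensions}\label{sec:odd}

Both constructions in this section start from a Fano family
\(\MM\to\DD\) given by Proposition~\ref{prop:family} with all \(d_i=1\).
Thus \(K_{M_t}\simeq H^{-1}\) for every \(t\), and \(h_0:M_0\to P\) has the
single positive-dimensional fiber \(F\simeq\PP^a\), over \(q_0\).

\subsection{Calabi--Yau hypersurfaces}

\begin{proposition}\label{prop:oddCY}
For every \(n\ge5\) there is a smooth family of \(n\)-folds whose
punctured fibers are strict Calabi--Yau with \(b_2=2\), and whose central
fiber satisfies all three conclusions of Proposition~\ref{prop:models}.
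\end{proposition}

\begin{proof}
Take \(\MM\) with four-dimensional fibers, and put \(k=n-3\ge2\). Let \(g\)
be a general form of bidegree \((1,k+1)\) on \(Q=P\times\PP^k\), and let
\(\XX\subset\MM\times\PP^k\) be the zero locus of its pullback. By
Bertini's theorem \(X_0\) is a smooth divisor in \(M_0\times\PP^k\). Hence
\(\XX\) is smooth over a small disc.

Every fiber has trivial canonical bundle by adjunction. For \(t\ne0\),
the fiber \(X_t\) is an ample divisor in the Fano manifold
\(M_t\times\PP^k\). By the Lefschetz theorem it is connected and simply
connected, with \(h^{p,0}=0\) for \(0<p<n\). Moreover \(H^2(X_t,\QQ)\) has
the basis \(H,L\), where \(L\) is the hyperplane class of \(\PP^k\). These
two classes then form a basis of \(H^2(X_0,\QQ)\) as well. This is
condition (ii) for the natural map \(X_0\to Q\).

The positive-dimensional fibers of this map sweep out \(F\times N\), where
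\(N\subset\PP^k\) is the hypersurface \(g(q_0,\cdot)=0\). This set is
nonempty of dimension \(k+1=n-2\), which gives (i).

To prove (iii), let \(\alpha H+\gamma L\) be a big class. The fibers of
\(X_0\to M_0\) have dimension at least \(k-1\ge1\). So through a general
point of \(X_0\) there is a curve on which \(H\) has degree zero and \(L\)
has positive degree. Section~\ref{subsec:div} gives \(\gamma>0\). The
fibers of \(X_0\to\PP^k\) give in the same way curves through general
points on which \(L\) has degree zero and \(H\) has positive degree. Hence
\(\alpha>0\), and the class is the pullback of an ample class on \(Q\).
Since \(K_{X_0}\) is trivial, all parts of Proposition~\ref{prop:models}
apply.
\end{proof}

\subsection{Canonically polarized quotients}

To keep \(b_2=1\), we work in a product of two copies of \(\MM\) and divide
by an involution that exchanges them.

\begin{proposition}\label{prop:oddK}
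For every odd \(n\ge5\) there is a smooth family of \(n\)-folds whose
punctured fibers are canonically polarized with \(b_2=1\), and whose
central fiber satisfies all three conclusions of
Proposition~\ref{prop:models}.
\end{proposition}

\begin{proof}
Take \(\MM\) with fibers of dimension \(\delta=n-1=2a\). Let \(\Lambda\) be
the pullback of \(\OO(1,1)\) from \(P\times P\) to \(\MM\times_\DD\MM\). The
exchange of the two factors lifts to \(\Lambda\), and it acts trivially on
the fibers of \(\Lambda\) over the diagonal.

The symmetric forms of bidegree \((j,j)\) have no common zero on
\(P\times P\). Choose general symmetric forms \(r_1,\dots,r_{\delta-1}\) of
bidegree \((1,1)\) and \(s_0,\dots,s_\delta\) of bidegree \((2,2)\). By
Bertini's theorem we may assume the following.
\begin{enumerate}
\item[(a)] Their zero divisors on \(M_0\times M_0\) are smooth and meet
transversally.
\item[(b)] The \(\delta+1\) forms \(s_i\) have no common zero on the diagonal
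of \(M_0\times M_0\).
\item[(c)] The common zero locus of the \(r_j\) meets
\((F\times M_0)\cup(M_0\times F)\) in dimension at most \(a+1=n-a\).
\end{enumerate}
Conditions (a) and (b) persist for small \(t\). Let
\(\mathcal V\subset\MM\times_\DD\MM\) be the common zero locus of the
\(r_j\), and put
\[
 \widetilde\XX=\{y_i^2=s_i\ \text{ for }0\le i\le\delta\}
 \subset\Lambda^{\oplus(\delta+1)}|_{\mathcal V}.
\]
By (a), this space is smooth and proper over the disc, of relative
dimension \(n\). The involution \((x,x',y)\mapsto(x',x,-y)\) preserves it. A
fixed point would have \(x=x'\) and \(y=0\), which (b) excludes. Let \(\XX\)
be the quotient by this free involution.

For \(t\ne0\), the manifold \(V_t\) is a complete intersection of ample
divisors in \(M_t\times M_t\). The manifold \(\widetilde X_t\) is obtained
from it by successive double covers branched along smooth ample
divisors. The Lefschetz theorem and \eqref{eq:cover} give
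\[
 H^i(\widetilde X_t,\QQ)\simeq H^i(M_t\times M_t,\QQ)\qquad(i\le2).
\]
Taking invariants, we find that \(X_t\) is connected, with \(b_1=0\) and
\(b_2=1\). The same then holds for \(X_0\). Adjunction and the Hurwitz
formula give, for every \(t\),
\[
 K_{\widetilde X_t}\simeq\Lambda^{-1+(\delta-1)+(\delta+1)}
 =\Lambda^{2\delta-1}.
\]
Hence \(X_t\) is canonically polarized for \(t\ne0\).

Let \(Q=\Sym^2P\), with the induced morphism \(X_0\to Q\). The class of
\(\OO(1,1)\) descends to an ample rational class on \(Q\), and
\(c_1(K_{X_0})\) is a positive multiple of its pullback. By (c), the
positive-dimensional fibers of \(X_0\to Q\) sweep out a set of
codimension at least \(a\ge2\).

This set is nonempty. Indeed, the \(\delta-1\) forms \(r_j\) have a common
zero on the \(\delta\)-dimensional projective variety
\(\{q_0\}\times h_0(M_0)\). So \(F\times\{x'\}\subset V_0\) for some
\(x'\in M_0\), and the preimage of this set in \(\widetilde X_0\) is
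contracted. Thus (i) holds. Conditions (ii) and (iii) follow from
\(b_2(X_0)=1\), and all parts of Proposition~\ref{prop:models} apply.
\end{proof}

\subsection{K\"ahler models and base change}

\begin{theorem}\label{thm:all}
Let \(n\ge4\). There are two smooth families of \(n\)-folds, one with
strict Calabi--Yau punctured fibers and one with canonically polarized
punctured fibers satisfying \(b_2=1\), such that neither central fiber is
bimeromorphic to a compact K\"ahler manifold with nef canonical bundle.
\end{theorem}

\begin{proof}
For even \(n\) use Theorem~\ref{thm:even} with \(\kappa=0\) and
\(\kappa=1\). For odd \(n\) use Propositions~\ref{prop:oddCY}
and~\ref{prop:oddK}.
\end{proof}

\begin{corollary}\label{cor:filling}
Let \(\XX\to\DD\) be the Calabi--Yau family of Theorem~\ref{thm:all}, and
let \(\XX^{(k)}\) be its base change by \(t\mapsto t^k\). Let \(\XX'\) be a
smooth family that is bimeromorphic to \(\XX^{(k)}\) over the disc and
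whose punctured fibers have vanishing real first Chern class. Then
\(X'_0\) is not K\"ahler.
\end{corollary}

\begin{proof}
After shrinking the disc, resolve the map
\(\XX'\dashrightarrow\XX^{(k)}\) by finitely many blowups of \(\XX'\) along
smooth centers. The strict transform of \(X_0\) is a component of the
central fiber of the resolution. It is therefore either the strict
transform of \(X'_0\) or an exceptional divisor over \(\XX'\).

An exceptional divisor is bimeromorphic to a projective bundle with
positive-dimensional fibers, and such a bundle has no nonzero
holomorphic form of top degree. Since \(K_{X_0}\) is trivial, this case
does not occur. Hence \(X'_0\) is bimeromorphic to \(X_0\). The real first
Chern class of \(X'_0\) vanishes by Ehresmann's theorem. If \(X'_0\) were
K\"ahler, its canonical bundle would be nef, contrary to
Theorem~\ref{thm:all}.
\end{proof}

\end{document}
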